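\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\fK}{\mathfrak K}
\newcommand{\cM}{\mathcal M}
\newcommand{\dr}{\mathrm{dr}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}

\title{Gaussian fluctuations and tracer diffusion in a dense soliton gas\\ for the focusing nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

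\begin{document}
\maketitle

\begin{abstract}
We analyze multi-soliton solutions of the focusing nonlinear Schr\"odinger equation with random eigenvalues, positions and phases. The number of solitons, the size of the region they occupy and the time of evolution are all of order $N$, and $N\to\infty$. We prove that the mass distribution deviates from the prediction of the kinetic theory by $\sqrt N$ times an explicit Gaussian field in space and time. We then add a tracer soliton and prove a functional central limit theorem for its position. In a homogeneous gas the limit is a Brownian motion, with the diffusion constant predicted by generalized hydrodynamics. We also compute the correction of order $1/N$ to the mean intensity. The gas need not be dilute or in equilibrium.
\end{abstract}

\section{Introduction}

We consider the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
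i\partial_T\psi+\tfrac12\partial_X^2\psi+|\psi|^2\psi=0,
\end{equation}
which governs wave envelopes in optical fibers and on deep water. Zakharov and Shabat \cite{ZS} showed that \eqref{nls} expresses the consistency of the linear system
\begin{equation}\label{lax}
\partial_Xq=\begin{pmatrix}-iz&\psi\\-\bar\psi&iz\end{pmatrix}q,\qquad
\partial_Tq=\begin{pmatrix}-iz^2+\frac i2|\psi|^2&z\psi+\frac i2\psi_X\\-z\bar\psi+\frac i2\bar\psi_X&iz^2-\frac i2|\psi|^2\end{pmatrix}q .
\end{equation}
To an eigenvalue $\lambda=\xi+i\eta$ in the upper half-plane $\C_+$ there corresponds a soliton, with $|\psi|=2\eta\operatorname{sech}(2\eta(X-X_0+2\xi T))$. Its mass is $4\eta$ and its velocity is $-2\xi$. When solitons with eigenvalues $z$ and $\lambda$ collide, the first is displaced by a distance $2K(z,\lambda)/\im z$, where
\begin{equation}\label{K}
K(z,\lambda)=\frac12\log\left|\frac{z-\bar\lambda}{z-\lambda}\right| .
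\end{equation}

The kinetic theory of solitons, begun by Zakharov \cite{Z} and extended to the dense NLS gas by El and Kamchatnov \cite{EK}, adds up these displacements. It uses macroscopic variables $(x,t)=(X,T)/N$, and describes the gas by a density of states $f(\lambda;x,t)\,d\nu(\lambda)$ and an effective velocity $v(z;x,t)$ satisfying
\begin{equation}\label{kinetic}
\partial_tf+\partial_x(vf)=0,\qquad v(z)=-2\re z+\int\frac{2K(z,\lambda)}{\im z}\,\bigl(v(z)-v(\lambda)\bigr)f(\lambda)\,d\nu(\lambda).
\end{equation}

These equations describe averages. A soliton in a random gas meets a random number of others, so after a time of order $N$ it should be at a random distance of order $\sqrt N$ from its kinetic trajectory. Generalized hydrodynamics gives precise predictions for this diffusion, and for the fluctuations of conserved quantities \cite{GHKV,DBD,BDE}. To our knowledge they have not been proved for the soliton gas of any partial differential equation. In a dense gas the solitons overlap, and there are no separate collisions to count. The solution is given by a determinant whose logarithm is of order $N^2$, and the fluctuations of one soliton appear in this logarithm only at order $\sqrt N$.

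In this paper we prove these predictions for the mass and for a tracer soliton in the NLS gas. Section \ref{s:setup} defines the gas, reviews earlier work and states the results. Section \ref{s:g} constructs the $g$-function. Section \ref{s:sums} replaces sums over solitons by integrals, keeping the random part of the error. Section \ref{s:det} evaluates the determinant. The theorems on the wave field are proved in Section \ref{s:solution}, and those on the tracer in Section \ref{s:kinetic}. The appendix contains the proofs of a few technical lemmas.

\section{$N$-soliton solutions, random soliton gases, and fluctuations}\label{s:setup}

We write $\xi$ and $\eta$ for the functions $\re\lambda$ and $\im\lambda$, and $K_\lambda$ for the function $K(\cdot,\lambda)$. We set $\sgn0=1$.

\subsection{Darboux transformations and the determinant formula}

We recall the classical way of adding a soliton \cite{NMPZ,GA}. Let $\psi$ solve \eqref{nls}, and let $q\ne0$ solve \eqref{lax} at $z=\lambda\in\C_+$. Put
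\begin{equation}\label{darboux}
P=\frac{qq^*}{|q|^2},\qquad \chi(z)=I-P+\frac{z-\lambda}{z-\bar\lambda}P,\qquad \widetilde\psi=\psi+4\eta P_{12}.
\end{equation}
Then $\widetilde\psi$ solves \eqref{nls}, and $\chi(z)$ maps solutions of \eqref{lax} for $\psi$ to solutions for $\widetilde\psi$.

Take distinct points $\lambda_1,\dots,\lambda_n\in\C_+$, positions $X_j\in\R$ and phases $\alpha_j$, and let
\[
\theta_j=\lambda_j(X-X_j)+\lambda_j^2T+\tfrac12\alpha_j,\qquad q_j=\bigl(e^{-i\theta_j},e^{i\theta_j}\bigr)^{\mathsf T}.
\]
Start from $\psi=0$ and apply \eqref{darboux} $n$ times, using $\widehat q_j=\chi_{j-1}(\lambda_j)\cdots\chi_1(\lambda_j)q_j$ at step $j$. The result $\psi$ is the multi-soliton solution with these data. Define
\begin{equation}\label{tau}
\tau(X,T)=\det\left[\frac{i\,q_j^*q_k}{\lambda_k-\bar\lambda_j}\right]_{j,k=1}^n .
\end{equation}
The following standard facts are verified in Appendix \ref{a:darboux}.

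\begin{lemma}\label{l:darboux}
\begin{enumerate}
\item[(a)] We have $\tau=\prod_j|\widehat q_j|^2/(2\eta_j)$ and
\[
\partial_X^2\log\tau=|\psi|^2,\qquad \partial_X\log\tau=\frac12\int_\R\sgn(X-X')\,|\psi(X',T)|^2\,dX'.
\]
\item[(b)] At $z=\lambda_n$ the first equation in \eqref{lax} has an $L^2$ solution $\varphi$, unique up to a factor. It can be normalized so that $|\varphi|=1/|\widehat q_n|$, and then
\[
\Bigl|\,\log|\varphi|+|\im\theta_n|\,\Bigr|\le1+2\sum_{j<n}K(\lambda_n,\lambda_j).
\]
\item[(c)] If the $\lambda_j$ lie in a fixed compact set, then $|\partial_X\log\tau|+|\partial_T\log\tau|\le Cn^2$.
\end{enumerate}
\end{lemma}

\subsection{Soliton gases and their fluctuations}

Random-phase multi-soliton solutions were introduced as a model of a dense NLS gas by Gelash and Agafontsev \cite{GA}; see the review \cite{Rev}. The diffusion of a quasiparticle in an integrable system was computed on physical grounds in \cite{GHKV,DBD}, and the correlations of the KdV soliton gas in \cite{BDE}. The first correction to the hydrodynamic limit is argued in \cite{HBDD} to come from long-range correlations.

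Rigorous fluctuation theorems of this kind are known for hard rods \cite{FFGS,FO} and for the box-ball system \cite{OSS}. For the Toda lattice in thermal equilibrium, Aggarwal \cite{A1,A2} located quasiparticles by the eigenvectors of the Lax matrix, proved an approximate collision rule, and derived the effective velocities. Aggarwal and Nicoletti \cite{AN} then obtained the Gaussian fluctuations. These are the results closest to ours, and our definition of the position of a soliton is taken from \cite{A1}.

For partial differential equations, a tracer in a deterministic gas was studied in \cite{GGJMM}. Doyon \cite{D} defined positions for the solitons of a KdV gas and related them to local observables. A central limit theorem for random NLS solitons was proved in \cite{GGMN}. There $(X,T)$ stays bounded and the norming constants are of order $1/N$, so the solution has a deterministic pointwise limit; the scale of \eqref{kinetic} is not reached. A Toda condensate with random scattering data is analyzed in \cite{MP}.

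A related work is the analysis of the NLS condensate by Gkogkou, Mazzuca and McLaughlin \cite{GMM}. They do not make the norming constants small. Instead they replace the sum over poles by $N$ times an integral and absorb the resulting large factor in a $g$-function. They locate a tracer by balancing its norming constant against the value of $g$ at its eigenvalue. Their poles are the nodes of a midpoint rule, so the quadrature error is $O(1/N)$ and can be dropped.

Our argument also involves a $g$-function and replaces sums by integrals, but with random nodes. The quadrature error is then of order $\sqrt N$, and the fluctuations are the response of $g$ to it. We work with the determinant \eqref{tau} in place of a Riemann--Hilbert problem, and compare it with the largest term of an expansion, an idea due to Lax and Levermore \cite{LL}. That method is normally used with an error $o(N^2)$ in the logarithm. The main work below is to bring the error down to $o(\sqrt N)$, for an expansion whose terms can cancel.

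\subsection{$N$-soliton solutions: hydrodynamic scaling}

\begin{assumption}[Random soliton gas]\label{ass}
\leavevmode
\begin{enumerate}
\item $\Sigma\subset\C_+$ is a compact rectangle, and $\nu\neq0$ is a finite measure on $\Sigma$. There are $C_0$ and $\gamma\in(0,1]$ such that every disk of radius $r$ has $\nu$-measure at most $C_0r^\gamma$.
\item $w(\lambda,y)\ge0$ is a Borel function on $\Sigma\times\R$ with bounded support. For every $\lambda$ we have $\int w(\lambda,y)\,dy=1$ and $|w(\lambda,y)-w(\lambda,y')|\le C_0|y-y'|$. We put $d\mu=w\,dy\,d\nu$.
\item The points $(\lambda_j,y_j)$, $j=1,\dots,n$, form a Poisson process of intensity $N\mu$, and $X_j=Ny_j$.
\item Given these points, the phases $\alpha_j$ are independent and uniform on $[0,2\pi)$.
\end{enumerate}
\end{assumption}

This assumption is in force throughout. The eigenvalues may fill curves or planar regions, and neither $\nu$ nor $w$ is required to be small. We write $\psi_N$ for the corresponding solution, and set
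\[
\mu_N=\frac1N\sum_{j=1}^n\delta_{(\lambda_j,y_j)},\qquad \kappa=\frac{\gamma}{40}.
\]

\subsection{The $g$-function problem for the gas}

For $(x,t)\in\R^2$ let $\vartheta(\lambda,y)=\im\bigl(\lambda(x-y)+\lambda^2t\bigr)$. Thus $\im\theta_j=N\vartheta(\lambda_j,y_j)$ at $(X,T)=(Nx,Nt)$. We usually omit $(x,t)$ from the notation.

\begin{problem}\label{p:g}
Find a continuous function $g:\Sigma\to\R$ such that
\[
g(z)=\int K(z,\lambda)\,\sgn\bigl(\vartheta(\lambda,y)-g(\lambda)\bigr)\,d\mu(\lambda,y),\qquad z\in\Sigma .
\]
\end{problem}

Fixed point equations of this type were introduced in generalized hydrodynamics by H\"ubner and Doyon \cite{HD}. We show in Section \ref{s:g} that the solution exists and is unique. Define
\begin{equation}\label{defs}
b(z)=\im(zx+z^2t)-g(z),\qquad a=\vartheta-g=b-\eta y,\qquad \sigma=\sgn a,\qquad \rho(\lambda)=\frac2\eta\,w\Bigl(\lambda,\frac{b(\lambda)}\eta\Bigr).
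\end{equation}
Write $(Ku)(z)=\int K(z,\lambda)u(\lambda)\,d\nu(\lambda)$. The \emph{dressing} $h^\dr$ of a function $h\in L^2(\nu)$ is the solution of
\begin{equation}\label{dress}
h^\dr+K(\rho h^\dr)=h .
\end{equation}
It depends on $(x,t)$ through $\rho$. We will see that $\eta^\dr>0$ and that
\begin{equation}\label{fv}
f=\tfrac12\rho\,\eta^\dr,\qquad v=-\frac{(2\xi\eta)^\dr}{\eta^\dr}
\end{equation}
solve \eqref{kinetic}. Finally, let $W$ be Gaussian white noise on $\Sigma\times\R$ with variance measure $\mu$, and put
\begin{equation}\label{Z}
Z_N[h](x,t)=\sqrt N\int h^\dr\sigma\,d(\mu_N-\mu),\qquad Z[h](x,t)=\int h^\dr\sigma\,dW .
\end{equation}

\subsection{Statement of the results}

We describe the distribution of mass by
\[
\cM_N(x,t)=\frac12\int_\R\sgn(Nx-X)\,|\psi_N(X,Nt)|^2\,dX,\qquad \cM(x,t)=2\int\eta\sigma\,d\mu .
\]
An increment of $\cM_N$ in $x$ is the mass in an interval. An increment in $t$ is, up to sign, the mass that has crossed a point. Its deterministic counterpart satisfies $\partial_x\cM=\int4\eta f\,d\nu$, which is the intensity given by the kinetic theory.

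\begin{theorem}\label{t:field}
Let $\fK\subset\R^2$ be compact and let $\varepsilon,p>0$. With probability $1-O(N^{-p})$,
\begin{equation}\label{field}
\sup_{\fK}\,\bigl|\cM_N-N\cM-2\sqrt N\,Z_N[\eta]\bigr|\le N^{1/2-\kappa+\varepsilon}.
\end{equation}
Moreover, $N^{-1/2}(\cM_N-N\cM)$ converges in law in $C(\fK)$ to the Gaussian field $2Z[\eta]$.
\end{theorem}

Next we add a tracer soliton with eigenvalue $\lambda_o\in\Sigma$, position parameter $Ny_o$ and an independent uniform phase. The point $\lambda_o$ may lie in the support of $\nu$. Since the gas is Poisson, this includes the case of a typical member of the gas. Let $\varphi$ be the eigenfunction at $\lambda_o$ of the enlarged solution. Let $X_N(t)$ and $S_N(t)$ be the mean and the standard deviation of the probability density proportional to $|\varphi(\cdot,Nt)|^2$.

\begin{theorem}\label{t:tracer}
For each $t$ the equation $a(\lambda_o,y_o;x,t)=0$ has a unique solution $x=x_o(t)$, and $\dot x_o=v(\lambda_o;x_o,t)$. For every $t_0>0$ we have $\sup_{|t|\le t_0}S_N(t)/\sqrt N\to0$ in probability, and
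\begin{equation}\label{tracer}
\frac{X_N(t)-Nx_o(t)}{\sqrt N}\ \longrightarrow\ \frac{Z[K_{\lambda_o}](x_o(t),t)}{\eta^\dr(\lambda_o;x_o(t),t)}
\end{equation}
in law in $C[-t_0,t_0]$, jointly with the convergence in Theorem \ref{t:field}.
\end{theorem}

\begin{corollary}[Homogeneous gas]\label{c:hom}
Suppose that $w$ is even in $y$, and independent of $y$ for $|y|\le Y_0$, where $Y_0>0$. Then $\rho$, $f$ and $v$ are independent of $(x,t)$ in a convex neighborhood $U$ of the origin, and for points of $U$,
\begin{equation}\label{chentsov}
\E\bigl(2Z[\eta](x,t)-2Z[\eta](x',t')\bigr)^2=\int(4\eta^\dr)^2\,\bigl|x-x'-v\,(t-t')\bigr|\,f\,d\nu .
\end{equation}
Let $y_o=0$, $v_o=v(\lambda_o)$ and $(v_ot_0,t_0)\in U$. Then $N^{-1/2}\bigl(X_N(t)-X_N(0)-Nv_ot\bigr)$ converges in law in $C[0,t_0]$ to a Brownian motion of variance $Dt$, where
\begin{equation}\label{D}
D=\int\left(\frac{2K_{\lambda_o}^\dr(\lambda)}{\eta^\dr(\lambda_o)}\right)^2|v_o-v(\lambda)|\,f(\lambda)\,d\nu(\lambda).
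\end{equation}
\end{corollary}

\begin{remark}
In \eqref{D}, the factor $|v_o-v|f$ is the collision rate, and the squared factor is the two-soliton displacement $2K/\eta_o$ with numerator and denominator dressed. This is the form predicted in \cite{GHKV,DBD}. Half the second $x$-derivative of \eqref{chentsov} at $(x',t')=(0,0)$ is $\int(4\eta^\dr)^2\delta(x-vt)f\,d\nu$, the ballistic correlation function of generalized hydrodynamics; compare \cite{BDE}.
\end{remark}

Our last result gives the first correction to the mean intensity.

\begin{theorem}\label{t:mean}
Let $t\in\R$, $\phi\in C_c^\infty(\R)$ and $\varepsilon>0$. Then
\[
\E\int\phi(x)|\psi_N(Nx,Nt)|^2dx=\int\phi\,\partial_x\cM\,dx+\frac1N\int\phi''F_1\,dx+O(N^{-1-\kappa+\varepsilon}),
\]
where $F_1(x,t)=\iint\rho(z)K_\lambda(z)K_\lambda^\dr(z)\,d\nu(z)\,d\nu(\lambda)$.
\end{theorem}

\begin{remark}
The $\lambda$-integral in $F_1$ runs over all the solitons, however far they are from $x$. This is a long-range effect of the kind discussed in \cite{HBDD}. Our results allow $w$ to be as concentrated as we like, but it is fixed as $N\to\infty$. The condensate itself, in which $w$ degenerates to a point mass, is not covered.
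\end{remark}

\section{The $g$-function}\label{s:g}

From now on $C$ and $c$ are positive constants independent of $N$. For $\im z\ge0$, $\lambda\in\Sigma$ and $0<r\le1/2$, the definition \eqref{K} and Assumption \ref{ass} give
\begin{equation}\label{kernel}
0\le K\le\frac12\log\Bigl(1+\frac C{|z-\lambda|}\Bigr),\qquad |\nabla K|\le\frac C{|z-\lambda|},\qquad \int_{|\lambda-z|\le r}(K+K^2)\,d\nu\le Cr^\gamma\log^2r .
\end{equation}
Hence $z\mapsto K(z,\cdot)$ is bounded and uniformly continuous with values in $L^2(\nu)$. Since $2K$ is the Green function of $\C_+$, we also have $\int u\,Ku\,d\nu\ge0$ for real $u\in L^2(\nu)$. This positivity is the reason that no diluteness assumption is needed.

\begin{lemma}\label{l:res}
Let $0\le\rho\le C_1$ be any Borel function on $\Sigma$. For $h\in L^2(\nu)$, equation \eqref{dress} has a unique solution, and
\[
\|h^\dr-h\|_\infty\le C\|h\|_{L^2(\nu)},\qquad \int\rho\,h_1^\dr h_2\,d\nu=\int\rho\,h_1h_2^\dr\,d\nu .
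\]
The constant $C$ depends on $\rho$ only through $C_1$.
\end{lemma}

\begin{proof}
The operator $u\mapsto K(\rho u)$ is bounded, self-adjoint and nonnegative on $L^2(\rho\,d\nu)$. So $I+K\rho$ has a self-adjoint inverse there, of norm at most one. Equation \eqref{dress} then defines $h^\dr-h$ at every point of $\Sigma$, and the Cauchy--Schwarz inequality gives the bound.
\end{proof}

Put $m(\lambda,\beta)=\int\sgn(\beta-\eta y)\,w(\lambda,y)\,dy$. The derivative $\partial_\beta m=2w(\lambda,\beta/\eta)/\eta$ is nonnegative, bounded and Lipschitz in $\beta$, and $\rho=\partial_\beta m(\cdot,b)$. Problem \ref{p:g} reads
\begin{equation}\label{beq}
b+K\bigl(m(\cdot,b)\bigr)=\eta x+2\xi\eta t .
\end{equation}

\begin{proposition}\label{p:gfun}
Problem \ref{p:g} has a unique solution. The functions $b$, $\rho$ and $h^\dr-h$, for fixed $h\in L^2(\nu)$, are Lipschitz in $(x,t)$ in the supremum norm on $\Sigma$. Furthermore
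\begin{equation}\label{db}
\partial_xb=\eta^\dr>0,\qquad\partial_tb=(2\xi\eta)^\dr\qquad\text{on }\Sigma .
\end{equation}
\end{proposition}

\begin{proof}
The map $b\mapsto\eta x+2\xi\eta t-K(m(\cdot,b))$ is continuous on $C(\Sigma)$. Since $|m|\le1$, its range is bounded and equicontinuous. Schauder's theorem gives a fixed point.

Let $b$ and $b'$ be solutions at $(x,t)$ and $(x',t')$. Write $m(\cdot,b')-m(\cdot,b)=\widetilde\rho\,(b'-b)$, where $0\le\widetilde\rho\le C$ and $|\widetilde\rho-\rho|\le C|b'-b|$. Then
\[
(I+K\widetilde\rho)(b'-b)=\eta(x'-x)+2\xi\eta(t'-t).
\]
Lemma \ref{l:res} gives uniqueness and the Lipschitz bound for $b$, hence also for $\rho$. Replacing $\widetilde\rho$ by $\rho$ makes a quadratic error, which gives the derivatives in \eqref{db}. If $u$ and $u'$ are the dressings of $h$ at the two points, then $(I+K\rho)(u'-u)=K((\rho-\rho')u')$, which gives the last Lipschitz bound. The inequality $\eta^\dr>0$ is proved in Appendix \ref{a:pos}.
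\end{proof}

The following consequence of the bracketing central limit theorem is proved in Appendix \ref{a:prob}.

\begin{lemma}\label{l:clt}
For any finite set of functions $h\in L^2(\nu)$ and any compact $\fK$, the fields $Z_N[h]$ converge jointly in law to the fields $Z[h]$, in the supremum norm on $\fK$. The limits are continuous.
\end{lemma}

\section{From sums to integrals}\label{s:sums}

Fix a compact set $\fK$. We write $A\prec B$, or $A=O_\prec(B)$, if for all $\varepsilon,p>0$ the inequality $|A|\le N^\varepsilon B$ holds with probability $1-O(N^{-p})$, \emph{simultaneously} for all $(x,t)\in\fK$ and all other parameters present.

Let $L=\log^2N$ and $K_N=\min(K,L)$. The two kernels differ only where $|z-\lambda|\le Ce^{-2L}$. By \eqref{kernel}, the $L^2(\nu)$ norm of $K(z,\cdot)-K_N(z,\cdot)$ is $O(N^{-p})$ for every $p$, uniformly in $z$. We call errors of this size negligible. A first moment bound on close pairs, and the Poisson tail bound, show that with probability $1-O(N^{-p})$,
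\begin{equation}\label{good}
n\le CN,\qquad K(\lambda_j,\lambda_k)\le L\quad(j\ne k),\qquad K(\lambda_o,\lambda_j)\le L .
\end{equation}
We work on this event.

\subsection{The quadrature error}

The error made in replacing $\mu$ by $\mu_N$ in Problem \ref{p:g} is
\begin{equation}\label{e}
e(z)=\int K_N(z,\lambda)\,\sigma\,d(\mu_N-\mu).
\end{equation}
Let $r=N^{-1/20}$, so that $r^{\gamma/2}=N^{-\kappa}$. Partition $\Sigma$ into $O(r^{-4})$ rectangles of diameter at most $r^2$, called cells. Write $\osc u$ for the largest oscillation of a function $u$ on a cell. Since $w$ is bounded, every cell $Q$ and interval $I$ satisfy
\begin{equation}\label{strip}
\mu\{\lambda\in Q,\ a\in I\}\le C\nu(Q)|I| .
\end{equation}
Appendix \ref{a:prob} derives the following estimates from Bernstein's inequality.

\begin{lemma}\label{l:conc}
For all cells $Q$ and intervals $I$,
\begin{equation}\label{conc}
(\mu_N-\mu)\{\lambda\in Q,\ a\in I\}\prec\Bigl(\frac{|I|}N\Bigr)^{1/2}+\frac1N,\qquad\|e\|_\infty\prec N^{-1/2},\qquad\osc e\prec N^{-1/2-\kappa}.
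\end{equation}
\end{lemma}

\subsection{The discrete $g$-function}

For $s\in\{\pm1\}^n$ define
\[
g_s(z)=\frac1N\sum_{j=1}^ns_jK_N(z,\lambda_j).
\]
A subscript $j$ on $\vartheta$, $a$ or $\sigma$ means evaluation at $(\lambda_j,y_j)$, and we regard $s$ as a function on these points. We call $s$ \emph{stable} at $(x,t)$ if
\begin{equation}\label{stable}
s_j\bigl(\vartheta_j-g_s(\lambda_j)\bigr)\ge-\frac{10L}N,\qquad j=1,\dots,n .
\end{equation}
This is a discrete and approximate form of Problem \ref{p:g}. It may have many solutions. The next proposition shows that they all agree to better than the size of the fluctuations.

\begin{proposition}\label{p:rigid}
For all stable $s$, the function $u=g_s-g$ satisfies
\begin{gather}
\|u\|_\infty\prec N^{-1/2},\qquad\osc u\prec N^{-1/2-\kappa},\qquad\|u-e^\dr\|_\infty\prec N^{-1/2-\kappa},\label{rigid1}\\
\sum_Q\Bigl|\int_{\lambda\in Q}(s-\sigma)\,d\mu_N+\int_Q\rho u\,d\nu\Bigr|\prec N^{-1/2-\kappa}.\label{rigid2}
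\end{gather}
The set $J=J(x,t)$ of indices at which some two stable vectors differ satisfies $|J|\prec N^{1/2-\kappa}$.
\end{proposition}

\begin{proof}
Put $\delta=\max(\|u\|_\infty,N^{-1/2})$. Every estimate below is a deterministic consequence of \eqref{conc}, so it does no harm that $s$ and $\delta$ depend on the sample.

\emph{Step 1: counting.} Choose for each cell an interval $I_Q$ of length at most $l\le C\delta$. Since $\delta\ge N^{-1/2}$, we have $r^{-4}(\delta/N)^{1/2}\le r^{-4}N^{-1/4}\delta=r\delta$. Summing \eqref{conc} over the cells and using \eqref{strip}, we find for every union of cells $V$ that
\begin{equation}\label{count}
\sum_Q\bigl|(\mu_N-\mu)\{\lambda\in Q,\,a\in I_Q\}\bigr|\prec r\delta,\qquad\sum_{Q\subset V}\mu_N\{\lambda\in Q,\,a\in I_Q\}\prec l\,\nu(V)+r\delta .
\end{equation}
By \eqref{stable}, $s_j=\sgn(a_j-u(\lambda_j))$ unless $|a_j-u(\lambda_j)|\le10L/N$. In particular $s_j=\sigma_j$ unless $|a_j|\le2\delta$. Hence
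\begin{equation}\label{flips}
\int_{\lambda\in V}|s-\sigma|\,d\mu_N\prec\delta\bigl(\nu(V)+r\bigr).
\end{equation}

\emph{Step 2: $u$ is nearly constant on cells.} Up to a negligible error,
\begin{equation}\label{ueq}
u(z)=e(z)+\int K_N(z,\lambda)(s-\sigma)\,d\mu_N .
\end{equation}
Let $V_z$ be the union of the cells that meet the disk $|\lambda-z|<r$. Then $\nu(V_z)\le Cr^\gamma$. Let $z'$ lie in the cell of $z$. By \eqref{flips} and the bound $K_N\le L$, the region $V_z$ contributes $O_\prec(\delta r^\gamma)$ to the integral in \eqref{ueq}, both at $z$ and at $z'$. Outside $V_z$ we have $|K_N(z,\lambda)-K_N(z',\lambda)|\le Cr$ by \eqref{kernel}. Together with the bound on $\osc e$, this gives
\begin{equation}\label{osc}
\osc u\prec\delta N^{-\kappa}.
\end{equation}

\emph{Step 3: the sum over a cell.} Let $u_Q$ be the value of $u$ at some point of $Q$. We make three replacements in $\int_{\lambda\in Q}(s-\sigma)\,d\mu_N$ and sum the absolute errors over $Q$.

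First replace $s$ by $\sgn(a-u_Q)$. This affects only points with $|a-u_Q|\le\osc u+10L/N$, so it costs $O_\prec(\delta N^{-\kappa})$ by \eqref{count} and \eqref{osc}. Next replace $\mu_N$ by $\mu$. The integrand is now $\pm2$ times the indicator of an $a$-interval of length at most $\delta$, so this costs $O_\prec(r\delta)$. Finally replace $u_Q$ by $u(\lambda)$, at a cost $C\osc u$.

The $y$-integral of $\sgn(a-u)-\sgn a$ against $w$ equals
\[
m(\cdot,b-u)-m(\cdot,b)=-\widetilde\rho\,u,\qquad0\le\widetilde\rho\le C,\quad|\widetilde\rho-\rho|\le C\delta .
\]
We conclude that
\begin{equation}\label{cells}
\sum_Q\Bigl|\int_{\lambda\in Q}(s-\sigma)\,d\mu_N+\int_Q\widetilde\rho u\,d\nu\Bigr|\prec\delta N^{-\kappa}.
\end{equation}

\emph{Step 4: closing the estimate.} On each cell outside $V_z$, the function $K_N(z,\cdot)$ is within $Cr$ of a constant of size at most $L$. The region $V_z$ contributes $O_\prec(\delta r^\gamma)$ to the integral in \eqref{ueq}, and also to $K(\widetilde\rho u)(z)$ by \eqref{kernel}. Therefore \eqref{flips}, \eqref{ueq} and \eqref{cells} give
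\begin{equation}\label{close}
\|u+K(\widetilde\rho u)-e\|_\infty\prec\delta N^{-\kappa}.
\end{equation}
Lemma \ref{l:res}, applied with $\widetilde\rho$, yields $\delta\prec N^{-1/2}+\delta N^{-\kappa}$. The last term can be absorbed, so $\delta\prec N^{-1/2}$. We may now replace $\widetilde\rho$ by $\rho$ in \eqref{cells} and \eqref{close}, with an error $O_\prec(N^{-1})$. One more use of Lemma \ref{l:res} completes the proof of \eqref{rigid1} and \eqref{rigid2}.

\emph{Step 5: the set $J$.} Fix one stable $s$. By \eqref{rigid1}, every other stable $s'$ has $\|g_{s'}-g_s\|_\infty\prec N^{-1/2-\kappa}$. So if $s_j'\ne s_j$ and $\lambda_j\in Q$, then $|a_j-u_Q|\prec N^{-1/2-\kappa}$. By \eqref{count}, the number of indices with this last property is $O_\prec(N^{1/2-\kappa})$.
\end{proof}

\begin{corollary}\label{c:linear}
For all stable $s$,
\begin{align}
\sum_js_j\eta_j&=\tfrac12N\cM+\sqrt N\,Z_N[\eta]+O_\prec(N^{1/2-\kappa}),\label{lin1}\\
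Ng_s(\lambda_o)&=Ng(\lambda_o)+\sqrt N\,Z_N[K_{\lambda_o}]+O_\prec(N^{1/2-\kappa}).\label{lin2}
\end{align}
\end{corollary}

\begin{proof}
Let $h\in L^2(\nu)$. By Lemma \ref{l:res}, \eqref{e} and \eqref{dress}, up to a negligible error,
\begin{equation}\label{dual}
\int\rho h\,e^\dr\,d\nu=\int\rho h^\dr e\,d\nu=\int K(\rho h^\dr)\,\sigma\,d(\mu_N-\mu)=\int(h-h^\dr)\,\sigma\,d(\mu_N-\mu).
\end{equation}
Since $\osc\eta\le r^2$, Proposition \ref{p:rigid} and \eqref{flips} give
\[
\int\eta s\,d\mu_N=\int\eta\sigma\,d\mu_N-\int\rho\eta\,e^\dr\,d\nu+O_\prec(N^{-1/2-\kappa}).
\]
Now \eqref{dual} with $h=\eta$ proves \eqref{lin1}. Next, $e^\dr(\lambda_o)=e(\lambda_o)-\int\rho K_{\lambda_o}e^\dr\,d\nu$. On the event \eqref{good} we may replace $K_N$ by $K$ in $e(\lambda_o)$. So \eqref{rigid1} and \eqref{dual} with $h=K_{\lambda_o}$ prove \eqref{lin2}.
\end{proof}

\section{Asymptotics of the determinant}\label{s:det}

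In this section the index set is either the gas alone or the gas together with the tracer. A vector of signs is called stable if its restriction to the gas is stable.

Let $k_j(\varsigma)=e^{i\lambda_j\varsigma}\in L^2(0,\infty)$. The matrix in \eqref{tau} is the Gram matrix of the vectors $k_j\otimes q_j$. Let $\mathbf e_{+1},\mathbf e_{-1}$ be the standard basis of $\C^2$. Then $\tau=\|\Omega\|^2$, where
\begin{equation}\label{wedge}
\Omega=\bigwedge_j(k_j\otimes q_j)=\sum_se^{-i\sum_js_j\theta_j}\,\Omega_s,\qquad\Omega_s=\bigwedge_j(k_j\otimes\mathbf e_{s_j}).
\end{equation}
The Gram matrix of $\Omega_s$ consists of two Cauchy blocks, one for each sign. Cauchy's determinant formula gives
\[
\|\Omega_s\|=\prod_j(2\eta_j)^{-1/2}\exp\Bigl(-\frac12\sum_{j\ne k}(1+s_js_k)K(\lambda_j,\lambda_k)\Bigr).
\]
So at $(X,T)=(Nx,Nt)$ the term with index $s$ in \eqref{wedge} has norm $Ae^{H(s)}$, where
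\begin{equation}\label{H}
H(s)=N\sum_js_j\vartheta_j-\frac12\sum_{j\ne k}s_js_kK(\lambda_j,\lambda_k)
\end{equation}
and $A>0$ depends only on the eigenvalues. Put $H^*(x,t)=\max_sH(s)$.

\begin{proposition}\label{p:det}
Every maximizer of $H$ at $(x,t)$ is stable at $(x',t)$ whenever $|x'-x|\le1/N$. Moreover
\begin{equation}\label{det}
\tfrac12\log\tau(Nx,Nt)=\log A+H^*(x,t)+O_\prec(N^{1/2-\kappa}).
\end{equation}
\end{proposition}

\begin{proof}
Changing the sign of $s_j$ changes $H$ by $-2s_j\ell_j$, where $\ell_j=N\vartheta_j-\sum_{k\ne j}s_kK(\lambda_j,\lambda_k)$. For an index $j$ of the gas, \eqref{good} gives
\begin{equation}\label{local}
\bigl|\ell_j-N(\vartheta_j-g_s(\lambda_j))\bigr|\le2L ,
\end{equation}
since the difference comes only from the diagonal term and the tracer. A maximizer has $s_j\ell_j\ge0$, and moving $x$ by $1/N$ changes $N\vartheta_j$ by $O(1)$. This proves the first assertion.

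\emph{Upper bound.} Fix a maximizer $s^*$, chosen without reference to the phases. Let $d(s)$ be the number of indices at which $s$ and $s^*$ differ, and put
\[
\mathcal Z=\sum_se^{H(s)+2d(s)} .
\]
If $s$ violates \eqref{stable} at $j$, then by \eqref{local} changing the sign of $s_j$ increases $H+2d$ by at least $16L-2\ge L$. This change is injective, so the vectors that violate \eqref{stable} at $j$ contribute at most $e^{-L}\mathcal Z$. Since $ne^{-L}\le1/2$, the stable vectors contribute at least half of $\mathcal Z$. They can differ from $s^*$ only on $J$ and at the tracer. Hence
\begin{equation}\label{Zbound}
\mathcal Z\le2\,(2e^2)^{|J|+1}e^{H^*}\le e^{H^*+B},\qquad B=3|J|+4\prec N^{1/2-\kappa}.
\end{equation}
As $\|\Omega\|\le A\mathcal Z$, this proves the upper bound in \eqref{det}.

\emph{Lower bound.} Here we use the phases to rule out cancellation. Condition on the points $(\lambda_j,y_j)$, fix $(x,t)$, and consider the vector polynomial
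\[
\Omega(\zeta)=\sum_s\zeta^{d(s)}e^{-i\sum_js_j\theta_j}\,\Omega_s .
\]
Then $\|\Omega(0)\|=Ae^{H^*}$, and $\|\Omega(\zeta)\|\le A\mathcal Z$ for $|\zeta|\le e^2$. Replacing each $\alpha_j$ by $\alpha_j+s_j^*\beta$ turns $\Omega$ into $\Omega(e^{i\beta})$ times a number of modulus one. So for each real $\beta$, the variable $\|\Omega(e^{i\beta})\|^2$ has the same conditional law as $\tau$.

We use Cartan's minimum modulus theorem \cite[Ch.~I, Theorem 11]{Le}. It states that if $P$ is analytic with $|P|\le e^B$ on $|\zeta|\le2e$ and $P(0)=1$, then for $0<\epsilon<1$,
\[
\log|P(\zeta)|\ge-\Bigl(2+\log\frac{3e}{2\epsilon}\Bigr)B
\]
on $|\zeta|\le1$, outside disks whose radii sum to at most $4\epsilon$. Let $P(\zeta)\Omega(0)$ be the orthogonal projection of $\Omega(\zeta)$ onto the line through $\Omega(0)$. By \eqref{Zbound} the theorem applies to $P$. Take $\epsilon=e^{-L}$. For every choice of the phases, we obtain $\|\Omega(e^{i\beta})\|\ge Ae^{H^*-CLB}$ outside a set of $\beta\in[0,2\pi)$ of measure at most $Ce^{-L}$. By Fubini's theorem,
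\[
\tfrac12\log\tau\ge\log A+H^*-CLB
\]
with conditional probability at least $1-Ce^{-L}$.

A union bound gives this inequality at all points of an $N^{-4}$-net in $\fK$. By Lemma \ref{l:darboux}(c) and \eqref{H}, both $\log\tau(Nx,Nt)$ and $H^*$ have Lipschitz constant $O(N^3)$ in $(x,t)$. This extends the lower bound to $\fK$.
\end{proof}

\section{Fluctuations of the solution to the NLS equation}\label{s:solution}

In this section there is no tracer. We apply the preceding results on a compact neighborhood of the set under consideration.

\begin{proof}[Proof of Theorem \ref{t:field}]
By Lemma \ref{l:darboux}(a), $\log\tau$ is convex in $X$ and its derivative at $(X,T)=(Nx,Nt)$ is $\cM_N(x,t)$. Hence
\[
\log\tau(X,T)-\log\tau(X-1,T)\le\cM_N(x,t)\le\log\tau(X+1,T)-\log\tau(X,T).
\]
Let $s^\pm$ maximize $H$ at $(x\pm1/N,t)$. Using $s^\pm$ as competitors at $(x,t)$ gives
\[
H^*(x+\tfrac1N,t)-H^*(x,t)\le\sum_js_j^+\eta_j,\qquad H^*(x,t)-H^*(x-\tfrac1N,t)\ge\sum_js_j^-\eta_j .
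\]
By Proposition \ref{p:det}, $\cM_N$ therefore lies between $2\sum s_j^-\eta_j$ and $2\sum s_j^+\eta_j$, up to $O_\prec(N^{1/2-\kappa})$. Both $s^+$ and $s^-$ are stable at $(x,t)$, so \eqref{lin1} proves \eqref{field}. The convergence in law follows from Lemma \ref{l:clt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mean}]
We integrate by parts twice, which removes $\log A$, and use Proposition \ref{p:det}:
\begin{equation}\label{parts}
\int\phi\,|\psi_N(Nx,Nt)|^2dx=\frac2{N^2}\int\phi''H^*\,dx+O_\prec(N^{-3/2}).
\end{equation}
Let $s$ be a maximizer and $u=g_s-g$. Up to negligible errors, $g_\sigma=g+e$ and
\[
\frac{H^*-H(\sigma)}{N^2}=\int(s-\sigma)\Bigl(\vartheta-\frac{g_s+g_\sigma}2\Bigr)d\mu_N=\int(s-\sigma)\Bigl(a-\frac u2\Bigr)d\mu_N-\frac12\int(s-\sigma)\,e\,d\mu_N .
\]

We claim that the first integral on the right is $O_\prec(N^{-1-\kappa})$. As in Step 3 of the proof of Proposition \ref{p:rigid}, replace $u$ by $u_Q$ and $s$ by $\sgn(a-u_Q)$ on each cell. All points involved have $|a|\prec N^{-1/2}$, so the cost is $O_\prec(N^{-1-\kappa})$. The integrand becomes
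\[
\bigl(\sgn(a-u_Q)-\sgn a\bigr)\bigl(a-\tfrac12u_Q\bigr).
\]
This function of $a$ is supported on an interval of length $|u_Q|$, has total variation $O(|u_Q|)$, and has integral zero. By the first two properties and \eqref{count}, replacing $\mu_N$ by $\mu$ costs $O_\prec(r/N)$. By the third, and because $w$ is Lipschitz, its $\mu$-integral over $Q$ is $O(|u_Q|^3\nu(Q))$. This proves the claim.

We evaluate the second integral cell by cell, using \eqref{conc}, \eqref{rigid1}, \eqref{rigid2} and \eqref{flips}. The result is
\begin{equation}\label{second}
\frac{H^*}{N^2}=\frac{H(\sigma)}{N^2}+\frac12\int\rho\,e\,e^\dr\,d\nu+O_\prec(N^{-1-\kappa}).
\end{equation}
The left side of \eqref{parts} is $O(n/N)$, and the two explicit terms in \eqref{second} have second moments bounded by a power of $N$. So the exceptional events do not affect expectations. The first and second moment formulas for a Poisson process give, up to a negligible error,
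\[
\E\,\frac{H(\sigma)}{N^2}=\mathcal F(\sigma),\qquad\E\int\rho\,e\,e^\dr\,d\nu=\frac{F_1}N,\qquad\text{where}\quad\mathcal F(s)=\int s\vartheta\,d\mu-\frac12\iint K\,s\otimes s\,d\mu\,d\mu .
\]
In the second identity we used $\sigma^2=1$ and $\int w\,dy=1$.

It remains to differentiate $\mathcal F(\sigma)$ in $x$. For every Borel function $s$ on $\Sigma\times\R$ with $|s|\le1$,
\[
\mathcal F(\sigma)-\mathcal F(s)=\int(\sigma-s)\,a\,d\mu+\frac12\iint K\,(s-\sigma)\otimes(s-\sigma)\,d\mu\,d\mu\ge0 .
\]
Thus $\mathcal F(\sigma)$ is a maximum of affine functions of $x$, and $\int\eta\sigma\,d\mu=\cM/2$ is a subgradient. This subgradient is continuous, so it is the derivative. Hence $2\int\phi''\mathcal F(\sigma)\,dx=\int\phi\,\partial_x\cM\,dx$, and the theorem follows from \eqref{parts} and \eqref{second}.
\end{proof}

\section{The tracer soliton and the kinetic theory}\label{s:kinetic}

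We first check that \eqref{fv} solves \eqref{kinetic}. By \eqref{db},
\[
f=\tfrac12\partial_x\,m(\cdot,b),\qquad vf=-\tfrac12\partial_t\,m(\cdot,b).
\]
This gives the continuity equation, in the sense of distributions. Since $\cM=2\int\eta\,m(\cdot,b)\,d\nu$, it also gives $\partial_x\cM=\int4\eta f\,d\nu$. The dressing equations for $\eta$ and $2\xi\eta$ read
\[
\eta^\dr=\eta-2Kf,\qquad-v\eta^\dr=2\xi\eta+2K(vf).
\]
Eliminating $\eta^\dr$ gives the second equation in \eqref{kinetic}.

\begin{proof}[Proof of Theorem \ref{t:tracer}]
Write $a_o(x,t)=a(\lambda_o,y_o;x,t)$ and $Z_N=Z_N[K_{\lambda_o}]$. Since $g$ is bounded, $a_o\to\pm\infty$ as $x\to\pm\infty$. The assertions about $x_o$ now follow from \eqref{db} and the implicit function theorem.

We add the tracer last in the Darboux construction, and mark quantities that include it by a subscript $+$. By Lemma \ref{l:darboux}, $|\varphi|^2=\tau/(2\eta_o\tau_+)$. All estimates below are uniform in $|t|\le t_0$.

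\emph{Large $|x|$.} By Chebyshev's inequality, $\sum_jK(\lambda_o,\lambda_j)\le CN$ with probability tending to one. Lemma \ref{l:darboux}(b) then gives $\log|\varphi(Nx,Nt)|=-N\eta_o|x|+O(N)$ for all real $x$. So there is a constant $R_0>1+\max|x_o(t)|$ such that
\begin{equation}\label{far}
|\varphi(Nx,Nt)|\le e^{-N\eta_o|x|/2}\min_{|x'-x_o(t)|\le1}|\varphi(Nx',Nt)|,\qquad|x|\ge R_0 .
\end{equation}

\emph{Bounded $x$.} Take $\fK=[-R_0,R_0]\times[-t_0,t_0]$, and let $\vartheta_o=\vartheta(\lambda_o,y_o)$. Maximizing \eqref{H} first over the sign of the tracer, we get
\[
H_+^*=\max_s\bigl\{H(s)+N|\vartheta_o-g_s(\lambda_o)|\bigr\}.
\]
Let $s'$ attain this maximum, and let $s$ maximize $H$. Then
\[
N|\vartheta_o-g_s(\lambda_o)|\le H_+^*-H^*\le N|\vartheta_o-g_{s'}(\lambda_o)| .
\]
Both vectors are stable. By \eqref{lin2} and Proposition \ref{p:det}, applied to $\tau$ and to $\tau_+$,
\begin{equation}\label{profile}
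\log|\varphi(Nx,Nt)|=c_N-\bigl|Na_o(x,t)-\sqrt N\,Z_N(x,t)\bigr|+O_\prec(N^{1/2-\kappa})\qquad\text{on }\fK,
\end{equation}
where $c_N$ is random but independent of $(x,t)$.

\emph{Concentration.} Put
\[
x=x_o(t)+\frac\omega{\sqrt N},\qquad\beta(t)=\eta^\dr(\lambda_o;x_o(t),t),\qquad\omega_N(t)=\frac{Z_N(x_o(t),t)}{\beta(t)},\qquad E_N=\frac{c_N-\log|\varphi|}{\sqrt N}.
\]
By Proposition \ref{p:gfun}, $\partial_xa_o$ is continuous and at least $c$ on $\fK$. By Lemma \ref{l:clt}, $Z_N$ is bounded and asymptotically equicontinuous in probability. So \eqref{profile} gives, for each fixed $R$,
\[
E_N=\beta\,|\omega-\omega_N|+o_P(1)\quad\text{for }|\omega|\le R,\qquad E_N\ge c|\omega|-O_P(1)\quad\text{on }\fK .
\]
Given $\varepsilon\in(0,1)$, we can therefore choose $R\ge2$ so that, for large $N$, the following hold with probability at least $1-\varepsilon$:
\begin{itemize}
\item $|\omega_N|\le R/2$, and $E_N\le c\varepsilon/4$ on an interval of fixed length around $\omega_N$;
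\item $E_N\ge c\varepsilon/2$ when $|\omega|\le R$ and $|\omega-\omega_N|\ge\varepsilon$;
\item $E_N\ge c|\omega|/2$ when $|\omega|\ge R$ and $|x|\le R_0$.
\end{itemize}
Consider the probability density in $\omega$ proportional to $|\varphi|^2$, that is, to $e^{-2\sqrt NE_N}$. By these three bounds and \eqref{far}, the integral of $1+\omega^2$ against it over $\{|\omega-\omega_N|\ge\varepsilon\}$ tends to zero. Since $\varepsilon$ is arbitrary, its mean is $\omega_N(t)+o_P(1)$ and its variance is $o_P(1)$. Lemma \ref{l:clt} gives the limit of $\omega_N$, jointly with that of $Z_N[\eta]$, and this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:hom}]
Let $\rho_0=2w(\lambda,0)/\eta$. Since $w$ is even, $m(\lambda,\beta)=\rho_0\beta$ for $|\beta|\le\eta Y_0$. Define $\eta^\dr$, $f$ and $v$ using $\rho_0$. Then $b=\eta^\dr(x-vt)$ solves \eqref{beq} for $(x,t)$ in
\[
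U=\bigl\{(x,t):\ |\eta^\dr(x-vt)|\le\eta Y_0\ \text{on }\Sigma\bigr\},
\]
which is a convex neighborhood of the origin. By uniqueness this is the solution, and $\rho=\rho_0$ on $U$.

Take two points of $U$ with difference $(\Delta x,\Delta t)$. The corresponding functions $\sigma$ differ, by $\pm2$, where $\eta y$ lies between the two values of $b(\lambda)$. The integral of $w$ over this set of $y$ is $f\,|\Delta x-v\Delta t|$. So the increment of $Z[h]$ has variance
\[
4\int(h^\dr)^2\,|\Delta x-v\Delta t|\,f\,d\nu .
\]
Taking $h=\eta$ gives \eqref{chentsov}.

For $y_o=0$ we have $x_o(t)=v_ot$. Along this line $b(\lambda)$ is monotone in $t$ for each $\lambda$. Increments of $Z[K_{\lambda_o}]$ over disjoint time intervals are therefore integrals of $W$ over disjoint sets, and are independent. The variance formula with $h=K_{\lambda_o}$ and $\Delta x=v_o\Delta t$, together with \eqref{tracer}, gives \eqref{D}.
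\end{proof}

\appendix
\section{Technical results}

\subsection{Proof of Lemma \ref{l:darboux}}\label{a:darboux}

Let $M$ be the matrix in \eqref{tau}, and put $\beta_j=(\lambda_j-\lambda_1)/(\lambda_j-\bar\lambda_1)$. With $P=q_1q_1^*/|q_1|^2$ we have
\[
\chi_1(\lambda_j)^*\chi_1(\lambda_k)=I-(1-\bar\beta_j\beta_k)P,\qquad\frac{i(1-\bar\beta_j\beta_k)}{\lambda_k-\bar\lambda_j}=\frac{2\eta_1}{(\bar\lambda_j-\lambda_1)(\lambda_k-\bar\lambda_1)} .
\]
So the Schur complement $M_{jk}-M_{j1}M_{1k}/M_{11}$, $j,k\ge2$, has the same form as $M$, with $q_j$ replaced by $\chi_1(\lambda_j)q_j$. Since $M_{11}=|q_1|^2/(2\eta_1)$, induction gives the product formula for $\tau$.

In the notation of \eqref{darboux}, the system \eqref{lax} gives $\partial_X\log|q|^2=2\eta(P_{11}-P_{22})$ and
\[
\partial_X^2\log|q|^2=16\eta^2|P_{12}|^2+8\eta\re\bigl(\psi\overline{P_{12}}\bigr)=|\widetilde\psi|^2-|\psi|^2,\qquad\bigl|\partial_T\log|q|^2\bigr|\le4|\xi|\eta+2\eta|\psi| .
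\]
Summing over the $n$ steps gives $\partial_X^2\log\tau=|\psi|^2$. It also gives (c), because each step increases $|\psi|$ by at most $2\eta$.

The singular values of $\chi_j(\lambda_k)$ are $1$ and $e^{-2K(\lambda_k,\lambda_j)}$. Hence
\begin{equation}\label{qbound}
|\im\theta_k|-2\sum_{j<k}K(\lambda_k,\lambda_j)\le\log|\widehat q_k|\le|\im\theta_k|+1 .
\end{equation}
So the convex function $\log\tau$ has slopes $\pm2\sum\eta_j$ at $X=\pm\infty$. This completes (a).

For (b), let $q'$ solve the same system as $\widehat q_n$, with $\det(\widehat q_n,q')=1$. Then $\varphi=\chi_n(\lambda_n)q'$ is the component of $q'$ orthogonal to $\widehat q_n$, so $|\varphi|=1/|\widehat q_n|$. The stated bound is \eqref{qbound}, and it shows that $\varphi\in L^2$. The Wronskian of two $L^2$ solutions is constant and integrable, hence zero, which gives uniqueness. \qed

\subsection{Positivity of $\eta^\dr$}\label{a:pos}

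Related positivity statements were proved by potential theory in \cite{KT}. Extend $\eta^\dr$ to the closed upper half-plane by $u(z)=\im z-K(\rho\eta^\dr)(z)$. This function is continuous, vanishes on $\R$, and satisfies $u-\im z\to0$ at infinity. In $\C_+$ it solves $\Delta u=\pi\rho u\,\nu$. So $u$ is superharmonic on $\{u<0\}$, and the minimum principle shows that this set is empty. Thus $u$ is nonnegative and subharmonic.

Suppose that $u(z_0)=0$ with $z_0\in\C_+$. For small $R$, let $A_R$ be the mean of $u$ on the circle $|z-z_0|=R$, and write $d=|\lambda-z_0|$. The Poisson inequality gives $u(\lambda)\le A_R(R+d)/(R-d)$ for $d<R$. By Jensen's formula,
\[
A_R=\frac12\int_{d<R}\log\frac Rd\,\rho u\,d\nu\le CA_R\int_{d<R}\Bigl(1+\log\frac Rd\Bigr)d\nu\le CR^\gamma A_R .
\]
So $A_R=0$ for small $R$, and the zero set of $u$ is open and closed in $\C_+$. Since $u$ is unbounded, this set is empty. \qed

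\subsection{Proofs of Lemmas \ref{l:clt} and \ref{l:conc}}\label{a:prob}

\begin{proof}[Proof of Lemma \ref{l:clt}]
We use the bracketing central limit theorem and its Poisson form \cite[Theorem 2.5.6 and Section 3.5.2]{VW}. Suppose that, for every $\epsilon\in(0,1)$, a class of functions is covered by at most $C\epsilon^{-C}$ brackets $\{F:F_-\le F\le F_+\}$ with $F_\pm\in L^2(\mu)$ and $\|F_+-F_-\|_{L^2(\mu)}\le\epsilon$. Then $\sqrt N(\mu_N-\mu)$ converges in law to $W$, uniformly over the class, and the limit is continuous in the $L^2(\mu)$ metric.

By Proposition \ref{p:gfun}, moving $(x,t)$ by at most $d\le1$ changes $h^\dr\sigma$ pointwise by at most
\[
Cd+C(1+|h|)\mathbf 1_{\{|a|\le Cd\}} .
\]
This function has $L^2(\mu)$ norm $O(\sqrt d)$. So the class $\{h^\dr\sigma:(x,t)\in\fK\}$ is covered by $O(\epsilon^{-4})$ brackets of size $\epsilon$, and it depends continuously on $(x,t)$ in $L^2(\mu)$. The same holds for a finite union of such classes.
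\end{proof}

\begin{proof}[Proof of Lemma \ref{l:conc}]
Bernstein's inequality for Poisson integrals \cite{RB} states that, for bounded $F$ and $\ell>0$,
\[
\mathbb P\Bigl(\Bigl|\int F\,d(\mu_N-\mu)\Bigr|>\sqrt{\frac{2\ell}N}\,\|F\|_{L^2(\mu)}+\frac{\ell}{3N}\|F\|_\infty\Bigr)\le2e^{-\ell}.
\]
With $\ell=N^\varepsilon$, a union bound applies to any $e^{CL}$ functions at once.

First take $(x,t)$ in an $N^{-2}$-net of $\fK$, and the endpoints of $I$ in $N^{-2}\mathbb Z$. Only a bounded range of endpoints matters. By \eqref{strip}, the first estimate in \eqref{conc} holds for these choices. Since $a$ is Lipschitz in $(x,t)$, a general set $\{\lambda\in Q,\,a\in I\}$ lies between two sets of this kind whose $\mu$-measures differ by $O(N^{-2})$. This proves the first estimate.

Next take $(x,t)$ in the same net, and $z,z'$ in an $e^{-3L}$-net of $\Sigma$ with $|z-z'|\le2r^2$. Splitting the integral at $|\lambda-z|=r$ and using \eqref{kernel}, we get
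\[
\|K_N(z,\cdot)\|_{L^2(\nu)}\le C,\qquad\|K_N(z,\cdot)-K_N(z',\cdot)\|^2_{L^2(\nu)}\le CLr^\gamma .
\]
Since $K_N\le L$, it follows that $e(z)\prec N^{-1/2}$ and $e(z)-e(z')\prec N^{-1/2}r^{\gamma/2}$. These bounds extend to all $z,z'$ in a common cell, because $K_N$ has Lipschitz constant at most $Ce^{2L}$.

Finally, moving $(x,t)$ off its net changes $\sigma$ only where $|a|\le CN^{-2}$. By the first estimate, this set has $(\mu_N+\mu)$-measure $O_\prec(r^{-4}/N)=O_\prec(N^{-4/5})$. So $e$ changes by $O_\prec(N^{-4/5})$, which is smaller than $N^{-1/2-\kappa}$.
\end{proof}

\end{document}
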